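\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{exmp}[theorem]{Example}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cpb}{\overline{\mathbf{CP}}{}^2}
\newcommand{\spinc}{spin\textsuperscript{c}}
\DeclareMathOperator{\id}{\mathsf{id}}
\DeclareMathOperator{\ind}{\mathsf{ind}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}

\begin{document}
\setcounter{tocdepth}{1}
\title{Framed monopole counts and exotic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper constructs exotic diffeomorphisms of infinite order on closed definite 4-manifolds, including a rational homology 4-sphere.
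It also constructs an exotic diffeomorphism that survives every number of stabilizations by $S^2\times S^2$, which answers a question of Orson, Powell and Randal-Williams.
Both are detected by the holonomy of the Dirac determinant line around a loop of 4-manifolds.
In the definite case, the framed Seiberg--Witten count shows that a diffeomorphism with nonzero holonomy has infinite order.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
A diffeomorphism of a 4-manifold is \emph{exotic} if it is isotopic to the identity topologically but not smoothly.
Since Ruberman's first examples~\cite{Rub98,Rub99}, gauge theory for families has found exotic diffeomorphisms in many settings~\cite{BK20,KM20,KMT23,KPT24,KLMM26}.
Most recently, Kang--Park--Taniguchi announced examples on $S^4$~\cite{KPT26}.
This paper takes up two questions about them.

The first is whether a closed \emph{definite} 4-manifold can carry an exotic diffeomorphism of infinite order.
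Such diffeomorphisms exist on definite manifolds with boundary~\cite{KPT24}, but the closed examples known to the author are all indefinite.

The second is whether every exotic diffeomorphism becomes smoothly isotopic to the identity after enough connected sums with $S^2\times S^2$.
This holds for closed simply connected manifolds~\cite{Qui86,GGHKP}, although one stabilization need not suffice~\cite{Lin23}.
Orson--Powell--Randal-Williams~\cite{OPRW25} pose the general question and leave it open.

Let $L$ be the quotient of $S^2\times S^2$ by the involution that is a reflection on one factor and the antipodal map on the other.
Let $M$ be the quotient by the antipodal map on both factors.
Both are rational homology spheres with fundamental group $\Z/2$.

\begin{theorem}\label{thm:infinite}
For every $n\ge0$ there is a closed oriented smooth 4-manifold $X_n$, with $b_1=b^+=0$ and $b_2=n$, and a diffeomorphism $f_n$ of $X_n$ such that:
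\begin{enumerate}
\item $f_n$ is topologically isotopic to the identity;
\item no nonzero power of $f_n$ is smoothly isotopic to the identity, or to any diffeomorphism supported in a 4-ball.
\end{enumerate}
The manifold $X_0$ is a rational homology 4-sphere, and $X_n=L\,\#\,n\cpb$ for $n\ge1$.
\end{theorem}

By (2), these diffeomorphisms cannot be obtained by implanting diffeomorphisms of $S^4$.

To \emph{stabilize} a diffeomorphism of $X$, isotope it to be the identity on a ball and extend it by the identity over $X\,\#\,k(S^2\times S^2)$.

\begin{theorem}\label{thm:stable}
There is a diffeomorphism of $M\,\#\,22(S^2\times S^2)$ which is topologically isotopic to the identity, and none of whose stabilizations is smoothly isotopic, or even smoothly pseudo-isotopic, to the identity.
\end{theorem}

The approach has a parallel in the framed theory of Li~\cite{Li26}.
There, monopoles are counted without dividing by the constant gauge transformations, so that reducibles are counted along with the other solutions.
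Gradings and orientations are then governed by the Dirac operator along loops of configurations.
Li observes that in the absence of a real structure the framed count on a definite manifold is always $1$.
The point used here is that this value $1$ carries information in families: it forces the Dirac determinant line to be trivial.
The loops here are loops of 4-manifolds, and the holonomy around the loop given by a diffeomorphism $f$ is an invariant $e_1(f)\in\R/\Z$.
The simplest form of the resulting criterion is as follows (see Theorem~\ref{thm:criterion}).

\begin{theorem}\label{thm:criterion_intro}
Let $f$ be an orientation-preserving diffeomorphism of a rational homology 4-sphere that preserves a \spinc\ structure.
If $e_1(f)\ne0$, then $f$ has infinite order in the smooth mapping class group.
\end{theorem}

Theorem~\ref{thm:infinite} comes from applying this criterion, and a variant of it, to a Dehn twist along $\Sigma(2,3,7)$.
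Theorem~\ref{thm:stable} uses the holonomy alone.

\subsection{Relations with other work}
The triviality of the determinant line (Proposition~\ref{prop:trivial}) is the case $b^+=0$ of a theorem of Baraglia~\cite[Thm.~1.1]{Bar21}, and the proof included below is his.
Dehn twists along Seifert manifolds were studied in~\cite{KMT23,KPT24}.
The step of turning a mapping class of finite order into a family over a skeleton of $B(\Z/m)$ is taken from~\cite{KPT24}.
The rational ball of Section~\ref{sec:twist} goes back to Fintushel--Stern~\cite{FS84} and is built here by Kawauchi's method~\cite{Kaw09}.

Theorem~\ref{thm:stable} is an analogue for diffeomorphisms of Kreck's stably exotic pair $\mathbf{RP}^4\#K3$ and $\mathbf{RP}^4\#11(S^2\times S^2)$~\cite{Kre84}.
Stolz~\cite{Sto88} showed that exotic structures of that kind are detected by an eta invariant.
In~\cite{OPRW25} there are diffeomorphisms that are topologically, but not smoothly, \emph{pseudo-isotopic} to the identity.
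The new feature of Theorem~\ref{thm:stable} is the topological isotopy.

\begin{rem}
The proofs depend on 2-torsion in $H_1$.
They do not decide whether a closed \emph{simply connected} definite 4-manifold can have an exotic diffeomorphism of infinite order.
\end{rem}

\subsection{Organization}
Section~\ref{sec:model} gives the finite-dimensional version of the argument.
Section~\ref{sec:holonomy} defines the holonomy invariant, and Section~\ref{sec:framed} proves the criterion for infinite order.
Sections~\ref{sec:twist} and~\ref{sec:stable} prove Theorems~\ref{thm:infinite} and~\ref{thm:stable}.
Unless stated otherwise, 4-manifolds are connected, oriented and smooth, and their diffeomorphisms and homeomorphisms preserve orientation.

\section{The finite-dimensional model}\label{sec:model}
The argument has two parts.
\emph{A framed count equal to one trivializes a determinant line, and a trivial flat line bundle has no holonomy around a torsion loop.}

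Let $B$ be a connected finite complex.
Let $V$ and $V'$ be complex vector bundles over $B$ of the same rank $k\ge1$, and let $U$ be a trivial real bundle.
The circle acts on $V$ and $V'$ by scalars and acts trivially on $U$.
Write $S^V$ for the fibrewise one-point compactification of $V$.
Suppose that
\[
F\colon S^{V\oplus U}\to S^{V'\oplus U}
\]
is a fibrewise pointed $S^1$-map which is the identity on $S^U$.
Its \emph{framed count} $\beta$ is its degree on a fibre.
This is the signed number of zeros of a generic perturbation of $F$, which need not be equivariant.

\begin{lem}\label{lem:degree}
The framed count is $1$, and $c_1(V)=c_1(V')$ in $H^2(B;\Z)$.
\end{lem}
\begin{proof}
Let $\tau$ and $\tau'$ be the equivariant Thom classes of $V\oplus U$ and $V'\oplus U$.
They have the same degree and $H^0_{S^1}(B;\Z)=\Z$, so $F^*\tau'=\beta\tau$.
Restricting to $S^U$ gives an equality of equivariant Euler classes in $H^*(B;\Z)[x]$:
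\[
x^k+c_1(V')x^{k-1}+\cdots=\beta\,\bigl(x^k+c_1(V)x^{k-1}+\cdots\bigr).
\]
Compare the coefficients of $x^k$ and of $x^{k-1}$.
\end{proof}

\begin{lem}\label{lem:flat}
Let $B$ be a connected manifold with $H^1(B;\R)=0$.
Let $\tilde B\to B$ be a cyclic covering of degree $d$, with generating deck transformation $\kappa$.
Let $\lambda\to\tilde B$ be a topologically trivial hermitian line bundle with a unitary connection whose curvature $\Omega$ satisfies $\sum_{j=0}^{d-1}(\kappa^j)^*\Omega=0$.
If the preimage of a loop $\gamma\subset B$ is a single loop $\tilde\gamma$, then $\lambda$ has trivial holonomy around $\tilde\gamma$.
\end{lem}
\begin{proof}
Let $\alpha$ be the connection form in a global unitary trivialization.
The form $\sum_j(\kappa^j)^*\alpha$ is closed and descends to $B$, where it is exact.
Its integral over $\gamma$ equals $\int_{\tilde\gamma}\alpha$, which therefore vanishes.
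\end{proof}

\begin{exmp}
Let $B=S^1\cup_mD^2$, and let $V$ be a flat line bundle with nontrivial holonomy.
Then $c_1(V)\ne0$ in $H^2(B;\Z)=\Z/m$, so there is no map $F$ as above with $V'$ trivial.
Over the circle $S^1\subset B$ such a map does exist.
Thus the holonomy around $S^1$ obstructs the extension of $F$ over the 2-cell.
Below, $S^1$ parametrizes a mapping torus and the 2-cell is an isotopy from an $m$-th power to the identity.
\end{exmp}

\section{The holonomy invariant}\label{sec:holonomy}
\subsection{Eta invariants in dimension five}
Let $T$ be a closed Riemannian \spinc\ 5-manifold with a unitary connection $A$ on the determinant line bundle.
Let
\[
\xi(T)=\tfrac12(\eta+\dim\ker D_A)\in\R/\Z
\]
be the reduced eta invariant.
Suppose that these data extend over a compact 6-manifold $W$ with $\partial W=T$, as a product near the boundary.
The Atiyah--Patodi--Singer theorem~\cite{APS75} gives
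\begin{equation}\label{eq:aps}
\xi(T)\equiv\frac1{48}\int_W(c^3-p_1c)\pmod\Z,\qquad c=\frac{i}{2\pi}F_A .
\end{equation}
The integrand vanishes wherever $A$ is flat.
In particular $\xi(T)$ does not change if the metric is altered on an open set where $A$ is flat.

\begin{lem}\label{lem:paste}
Let $T_1,T_2,T_3$ be compact Riemannian \spinc\ 5-manifolds with connections.
Suppose they have a common spin boundary $H$, near which the metrics are the same product and the connections are trivial.
Then
\[
\xi(T_1\cup-T_3)=\xi(T_1\cup-T_2)+\xi(T_2\cup-T_3).
\]
\end{lem}
\begin{proof}
Attach the three manifolds $T_i\times[0,1]$ to $H\times(\text{hexagon})$ along alternate sides.
The result is a bordism between the two sides of the equation.
Its connection is trivial on $H\times(\text{hexagon})$.
On $T_i\times[0,1]$ the integrand of~\eqref{eq:aps} is a 6-form pulled back from $T_i$, so it vanishes.
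\end{proof}

\subsection{Mapping tori}
Let $X$ be a closed 4-manifold with $b_1(X)=0$.
Let $\fs$ be a \spinc\ structure with
\begin{equation}\label{eq:index}
c_1(\fs)^2=\sigma(X),
\end{equation}
so that the Dirac operator has index zero.

The automorphism group of $\fs$ is homotopy equivalent to $S^1$.
Hence, for a bundle with fibre $X$ over $B$ whose monodromy preserves $\fs$, the only obstruction to extending $\fs$ over the vertical tangent bundle lies in $H^3(B;\Z)$.
The extensions form a torsor over $H^2(B;\Z)$.
In particular, if $g^*\fs=\fs$, then the mapping torus $T_g$ has a unique \spinc\ structure extending $\fs$.

\begin{defn}
A diffeomorphism $r$ of $X$ has \emph{type 1} if $c_1(\fs)$ is torsion and $r^*\fs=\fs$.
It has \emph{type 2} if $r^*c_1(\fs)=-c_1(\fs)$ in $H^2(X;\R)$ and $(r^2)^*\fs=\fs$.

Let $r$ have type $d$, and let $\kappa$ generate the deck group of $T_{r^d}\to T_r$.
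A metric and a connection on $T_{r^d}$ are \emph{balanced} if the metric is $\kappa$-invariant and $\sum_{j=0}^{d-1}(\kappa^j)^*F_A=0$.
Define
\[
e_d(r)=\xi(T_{r^d})\in\R/\Z
\]
using balanced data.
\end{defn}

For $d=1$, balanced means that $A$ is flat.
For $d=2$, it means that the curvature is anti-invariant, as it is for the real connections of~\cite{Li26}.

\begin{lem}\label{lem:welldefined}
Balanced data exist, and $e_d(r)$ does not depend on them.
\end{lem}
\begin{proof}
Put $T=T_{r^d}$.
Since $b_1(X)=0$, the restriction $H^2(T;\R)\to H^2(X;\R)$ is injective.
So for any connection $A$, the form $\sum_j(\kappa^j)^*F_A$ is the differential of an invariant 1-form.
Subtracting $1/d$ times that 1-form from $A$ gives a balanced connection.

Two balanced connections differ by $a_++a_-$, where $a_+$ is closed and invariant and $\sum_j(\kappa^j)^*a_-=0$.
First change the metric through invariant metrics and add $a_-$, and apply~\eqref{eq:aps} to $T\times[0,1]$.
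The form $c$ vanishes if $d=1$.
If $d=2$, then $c$ is anti-invariant and $p_1$ is invariant, and $\kappa$ preserves orientation.
In both cases the integral is zero.

Now add $a_+$.
By~\eqref{eq:aps}, $\xi$ changes by a constant multiple of $\int_Ta_+\wedge(3c^2-p_1)$.
The class of $a_+$ is pulled back from the base circle, because $b_1(X)=0$.
So this integral is a multiple of $3c_1(\fs)^2-3\sigma(X)$, which is zero by~\eqref{eq:index}.
\end{proof}

\begin{lem}\label{lem:hom}
The invariant $e_1$ is a homomorphism on the group of diffeomorphisms of type 1.
It vanishes on those that are smoothly pseudo-isotopic to the identity.
\end{lem}
\begin{proof}
Given $g$ and $h$, there is an $X$-bundle over a pair of pants whose boundary consists of the mapping tori of $g$, $h$ and $(gh)^{-1}$.
The structure $\fs$ extends over it.
The real second cohomology of the total space injects into that of $X$, so the determinant line bundle has a flat connection.
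Additivity now follows from~\eqref{eq:aps}.

A pseudo-isotopy from $g$ to the identity gives a diffeomorphism $T_g\cong X\times S^1$ that is the identity on one fibre.
So $e_1(g)=e_1(\id)=0$.
\end{proof}

\begin{lem}\label{lem:sum}
Let $X'$ be a closed 4-manifold with $b_1=0$ and a torsion \spinc\ structure $\fs'$.
Let $g$ be a diffeomorphism that preserves $\fs'$ and is the identity on a ball.
Choose a flat connection on the determinant line bundle over $T_g$.
Let $e^{2\pi ia}$ be its holonomy around the circle traced by the centre of the ball.

Let $Z$ be a closed simply connected spin 4-manifold with $\sigma(X')+\sigma(Z)=0$.
Then $g\#\id$ has type 1 on $X'\#Z$ for the sum of $\fs'$ and the spin structure, and
\[
e_1(g\#\id)=\xi(T_g)\pm a\,\frac{\sigma(Z)}{16}.
\]
\end{lem}
\begin{proof}
Near the circle, the data on $T_g$ are the product spin structure on $B^4\times S^1$, bounding in the circle direction, twisted by a flat line bundle from $S^1$.
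This line bundle has holonomy $e^{2\pi ib}$ with $2b\equiv a\pmod\Z$.
Twist the spin structure on $Z\times S^1$ by the same line bundle.
The fibrewise connected sum gives a \spinc\ bordism, with flat connection, from $T_g\sqcup(Z\times S^1)$ to $T_{g\#\id}$.
In particular $g\#\id$ preserves the \spinc\ structure, and $e_1(g\#\id)=\xi(T_g)+\xi(Z\times S^1)$.

Apply~\eqref{eq:aps} to $Z\times D^2$, with $c$ pulled back from $D^2$ and of integral $\pm2b$.
This gives $\xi(Z\times S^1)=\pm2b\,\sigma(Z)/16$.
Finally, $\sigma(Z)/16$ is an integer by Rokhlin's theorem.
\end{proof}

\section{Framed counts in families}\label{sec:framed}
In this section $X$ is closed with $b_1(X)=b^+(X)=0$, and $\fs$ satisfies~\eqref{eq:index}.

\begin{prop}[Baraglia~\cite{Bar21}]\label{prop:trivial}
Let $E\to B$ be a smooth bundle with fibre $X$ over a compact connected base.
Suppose that $\fs$ extends over the vertical tangent bundle.
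Then the determinant line bundle $\lambda\to B$ of the family of Dirac operators is topologically trivial.
\end{prop}
\begin{proof}
Choose fibrewise metrics.
Since $b^+=0$, there is a family of reference connections with anti-self-dual curvature.
Since $b_1=0$, the quotient of the configuration space by the framed gauge group is the Coulomb slice.
(If $E$ has no section to supply basepoints, use the gauge transformations $e^{iu}$ with $\int_Xu=0$ as the framed gauge group.)
The constant gauge transformations give a residual circle action.

Finite-dimensional approximation of the Seiberg--Witten map on this slice~\cite{BF04,Szy10,BK22} gives a fibrewise pointed $S^1$-map
\[
F\colon S^{V\oplus U}\to S^{V'\oplus U\oplus H^+},\qquad V-V'=\ind D\in K(B).
\]
Its restriction to $S^U$ is the inclusion, and $U$ may be taken trivial.
Here $H^+=0$, and $V$ and $V'$ have the same rank by~\eqref{eq:index}.
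By Lemma~\ref{lem:degree}, the framed count is $1$ and $c_1(\ind D)=0$.
\end{proof}

Two theorems of Bismut--Freed~\cite{BiF86} will be used.
Suppose that $E\to B$ is given fibrewise metrics, a horizontal distribution, and a connection $A$ on the determinant line bundle of the vertical \spinc\ structure.
Then $\lambda$ has a natural unitary connection, with the following properties.
\begin{itemize}
\item Its curvature is a constant multiple of the fibre integral of $c^3-p_1c$, where $p_1$ is the Pontryagin form of the vertical tangent bundle.
\item When the index is zero, its holonomy around a loop $\gamma$ is $\lim_{\epsilon\to0}\exp(\mp2\pi i\,\xi_\epsilon)$.
Here $\xi_\epsilon$ is the reduced eta invariant of $E|_\gamma$ when the metric on $\gamma$ is scaled by $\epsilon^{-2}$.
\end{itemize}

\begin{theorem}\label{thm:criterion}
If $r$ has type $d$ and $e_d(r)\ne0$, then $r$ has infinite order in $\pi_0\Diff(X)$.
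\end{theorem}
\begin{proof}
Suppose that $r^m$ is smoothly isotopic to the identity for some $m>0$.
One may take $m$ even.
The isotopy extends the bundle $T_r\to S^1$ over $S^1\cup_mD^2$.
Thicken this complex to a compact manifold $B$.
This gives a smooth $X$-bundle $E\to B$ and a loop $\gamma$ generating $\pi_1(B)=\Z/m$, with $E|_\gamma=T_r$.
Note that $H^1(B;\R)=H^2(B;\R)=0$.

Let $\tilde B\to B$ be the connected $d$-fold cover, with deck transformation $\kappa$, and let $\tilde E$ be the pullback of $E$.
The preimage of $\gamma$ is a single loop $\tilde\gamma$, and $\tilde E|_{\tilde\gamma}=T_{r^d}$.
The monodromy of $\tilde E$ preserves $\fs$, and $H^3(\tilde B;\Z)=0$.
So $\fs$ extends over the vertical tangent bundle of $\tilde E$.

Pull back fibrewise metrics and a horizontal distribution from $E$.
For any connection $A$, the closed form $\sum_j(\kappa^j)^*F_A$ descends to $E$ and is exact on a fibre.
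The map $H^2(E;\R)\to H^2(X;\R)$ is injective, since $H^2(B;\R)=0$ and $b_1(X)=0$.
So, as in Lemma~\ref{lem:welldefined}, one can choose $A$ with $\sum_j(\kappa^j)^*F_A=0$.
That is, $c=0$ if $d=1$ and $\kappa^*c=-c$ if $d=2$.

The form $c^3-p_1c$ is odd in $c$.
Hence the curvature of $\lambda\to\tilde B$ satisfies the hypothesis of Lemma~\ref{lem:flat}.
By Proposition~\ref{prop:trivial}, $\lambda$ is topologically trivial.
Therefore its holonomy around $\tilde\gamma$ is trivial.

On the other hand, the data on $\tilde E|_{\tilde\gamma}$ are balanced for every $\epsilon$.
By Lemma~\ref{lem:welldefined}, the holonomy is $\exp(\mp2\pi i\,e_d(r))$.
Hence $e_d(r)=0$.
\end{proof}

On a rational homology sphere every \spinc\ structure is torsion and satisfies~\eqref{eq:index}.
So Theorem~\ref{thm:criterion_intro} is the case $d=1$.

\section{A Dehn twist of infinite order}\label{sec:twist}
The topological isotopies in this section and the next come from the following special case of~\cite[Thm.~A]{OP25}, which builds on~\cite{Per86,Qui86,GGHKP}.

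\begin{theorem}[Orson--Powell]\label{thm:OP}
Let $Z$ be a compact simply connected topological 4-manifold whose boundary is a nonempty union of integral homology spheres.
Let $h$ be a homeomorphism that fixes $\partial Z$ pointwise and acts trivially on $H_2(Z;\Z)$.
Then $h^2$ is isotopic to the identity relative to $\partial Z$.
If $\partial Z$ is connected, so is $h$.
\end{theorem}

\subsection{Symmetries of the Brieskorn sphere}
Let $K\subset S^3$ be the figure-eight knot.
Its symmetry group is dihedral of order eight and acts linearly on $S^3$.
The following classical facts about this action will be used.
\begin{itemize}
\item The orientation-preserving subgroup $\Gamma$ is a Klein four-group.
It contains two strong inversions and their product $\rho$.
\item The involution $\rho$ is central and preserves the orientation of $K$.
\item There is an involution $\nu$ that reverses the orientations of $S^3$ and of $K$.
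It has exactly two fixed points, both on $K$.
\end{itemize}
Let $Q$ be the trace of $(-1)$-surgery on $K$, and let $Y=\partial Q$.
The group $\Gamma$ acts on $Q$, linearly on each handle.
The strong inversions act by $-1$ on $H_2(Q)=\Z$ and have two-dimensional fixed sets.
Up to orientation $Y$ is $\Sigma(2,3,7)$, and its Rokhlin invariant is $1$.

\begin{lem}\label{lem:circle}
There is an effective action of $S^1=\R/\Z$ on $Y$ such that:
\begin{enumerate}
\item $\tfrac12\in S^1$ acts as one of the strong inversions, say $\iota$;
\item $\rho(\theta\cdot y)=(-\theta)\cdot\rho(y)$;
\item the action does not lift to the spin structure of $Y$.
\end{enumerate}
\end{lem}
\begin{proof}
Draw the Borromean rings $K_1\cup K_2\cup K_3$ as ellipses in the coordinate planes.
Then $Y$ is obtained by surgery with coefficients $(-1,-1,+1)$.
Blowing down $K_2$ and $K_3$ turns $K_1$ into $K$.
Blowing down $K_1$ and $K_2$ instead turns $K_3$ into a trefoil.

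Let $R$ be the half-turn about the axis normal to the plane of $K_1$.
It preserves the orientation of $K_1$, reverses the other two components, and extends over all the Dehn fillings.
On the exterior of $K$ it is a nontrivial involution preserving the meridian and longitude classes.
As $K$ is hyperbolic, $R$ is isotopic to $\rho$ there.

On the trefoil exterior, $R$ reverses the meridian.
So it inverts the regular fibre, which generates the centre of the trefoil group and is homologous to six meridians.
The image of this fibre generates the infinite cyclic centre of $\pi_1(Y)$.
Hence $\rho$ inverts the centre of $\pi_1(Y)$, and exactly one strong inversion $\iota$ fixes it.

By Meeks--Scott~\cite{MS86}, $\Gamma$ acts by isometries of a geometric structure on $Y$.
Take the isometric circle action along the Seifert fibres.
Then $\rho$ reverses the fibres, which gives (2).
The isometry $\iota$ preserves the orientations of the fibres and of the base orbifold $S^2(2,3,7)$.
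It therefore acts trivially on the base and lies in the circle, which gives (1).

An involution with a fixed set of codimension two lifts to the spin structure only with order four.
Since $\iota$ is such an involution, (3) follows from (1).
\end{proof}

\subsection{The manifolds}
Let $Y_0$ be the $0$-surgery on $K$.
The involution $\nu$ acts freely on the exterior of $K$.
On the boundary torus it rotates the meridian by $\pi$ and reflects the longitude.
It therefore extends to a free orientation-reversing involution of $Y_0$, commuting with the extension of $\rho$.
Let
\[
E=(Y_0\times[-1,1])/(\nu\times-1).
\]
This is an orientable 4-manifold with boundary $Y_0$.

The manifold $Y$ is obtained from $Y_0$ by an integral surgery on the core of the surgery torus.
This core is isotopic to a meridian $\mu$ of $K$.
Let $N$ be the result of attaching the corresponding 2-handle to $E$, oriented so that $\partial N=-Y$.

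\begin{lem}\label{lem:ball}
The manifold $N$ is a rational homology ball with $\pi_1(N)=\Z/2$, and $\rho$ extends over $N$.
\end{lem}
\begin{proof}
The involution $\nu$ acts on $H_1(Y_0)$ by $+1$, and on $H_2(Y_0)$ and $H_3(Y_0)$ by $-1$.
So $E$ has the rational homology of a circle, generated by $\mu$, and $N$ is a rational homology ball.

The group $\pi_1(Y_0)$ has index two in $\pi_1(E)$ and is normally generated by $\mu$.
Hence $\pi_1(N)=\Z/2$.

The involution $\rho$ commutes with $\nu$, so it acts on $E$.
It acts by rotations on the attaching solid torus, so it extends over the handle.
\end{proof}

Put
\[
Q_0=-N,\qquad Q_n=Q\,\#\,(n-1)\cpb\quad(n\ge1),\qquad X_n=N\cup_YQ_n .
\]
Then $b_1(X_n)=b^+(X_n)=0$ and $b_2(X_n)=n$.
For $n\ge1$, form the connected sums equivariantly at fixed points of $\iota$, using complex conjugation on $\cpb$.
Then $\iota$ extends to an involution of $Q_n$ that acts by $-1$ on $H^2(Q_n)$.

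Seen from $Q$, the 2-handle of $N$ is attached along a $(-1)$-framed meridian of $K$.
Blowing it down shows that $X_1$ is the connected sum of $\cpb$ with the union of $E$ and the $0$-trace of $K$.
By Levine~\cite{Lev23}, this union is diffeomorphic to the one obtained from the unknot, which is $L$.
So $X_n=L\,\#\,n\cpb$ for $n\ge1$.

Fix a $\rho$-equivariant collar $Y\times[0,1]\subset N$ with $Y\times\{1\}=\partial N$.
Let $\chi\colon[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$.
The \emph{Dehn twist} $f$ of $X_n$ is the identity outside the collar, and on the collar it is
\[
f(y,t)=(\chi(t)\cdot y,\,t).
\]
For $n\ge1$ it has a square root $r$.
This is the identity on the rest of $N$, the map $(y,t)\mapsto(\tfrac12\chi(t)\cdot y,t)$ on the collar, and $\iota$ on $Q_n$.

Let $\fs$ be any \spinc\ structure on $X_0$.
For $n\ge1$, let $\fs$ be a \spinc\ structure whose first Chern class on $Q_n$ is the sum of a diagonal basis.
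In both cases~\eqref{eq:index} holds.
Since $Y$ is a homology sphere, a \spinc\ structure on $X_n$ is determined by its restrictions to $N$ and $Q_n$.
Hence $f^*\fs=\fs$.
So $f$ has type 1 on $X_0$, and $r$ has type 2 on $X_n$ for $n\ge1$.

\subsection{The holonomy of the twist}
\begin{prop}\label{prop:half}
On $X_0$ one has $e_1(f)=\frac12$.
On $X_n$ with $n\ge1$ one has $e_2(r)=\frac12$.
\end{prop}
\begin{proof}
Up to the direction of the base circle, which does not affect the value $\frac12$,
\[
T_f=(N\times S^1)\cup_\psi(Q_n\times S^1),\qquad\psi(y,\theta)=(\theta\cdot y,\theta).
\]
For $n\ge1$, the deck transformation of $T_f\to T_r$ is $(x,\theta)\mapsto(x,\theta+\frac12)$ on $N\times S^1$ and $(x,\theta)\mapsto(\iota x,\theta+\frac12)$ on $Q_n\times S^1$.

Let $S^1_b$ and $S^1_p$ denote the circle with its bounding and its periodic spin structure.
By Lemma~\ref{lem:circle}(3), $\psi$ interchanges the spin structures $Y\times S^1_b$ and $Y\times S^1_p$.
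The \spinc\ structure of $T_f$ is therefore that of
\[
(N\times S^1_b)\cup_\psi(Q_n\times S^1_p).
\]

Choose a flat connection on $N$, trivial near $Y$.
On $Q_0$ do the same.
On $Q_n$ with $n\ge1$, choose a connection that is trivial near $Y$ and has $\iota$-anti-invariant curvature.
This is possible because $\iota$ acts by $-1$ on $H^2(Q_n,Y;\R)=H^2(Q_n;\R)$.
Pull these connections back to $T_f$.
Choose a metric, invariant under the deck transformation if $n\ge1$, that is a product with $S^1$ outside a small neighbourhood of $Y\times S^1$.
These data are balanced, so it remains to compute $\xi(T_f)$.

Let $Z$ be a simply connected spin 4-manifold with $\partial Z=-Y$.
Since $Y$ has Rokhlin invariant $1$, the integer $\sigma(Z)/8$ is odd.
Applying Lemma~\ref{lem:paste} twice gives
\begin{align*}
\xi(T_f)={}&\xi\bigl((N\cup-Z)\times S^1_b\bigr)
+\xi\bigl((Z\times S^1_b)\cup_\psi(-Z\times S^1_p)\bigr)\\
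&+\xi\bigl((Z\cup Q_n)\times S^1_p\bigr).
\end{align*}

The first manifold bounds $(N\cup-Z)\times D^2$ with a flat connection.
The second is spin with trivial connection, and $\Omega_5^{\mathrm{spin}}=0$.
By~\eqref{eq:aps}, the first two terms vanish.

For the third term one may use the product metric, since this changes the metric only where the connection is flat.
The spectrum of the Dirac operator is then symmetric.
Its kernel is the space of harmonic spinors of both chiralities on $Z\cup Q_n$.
So the third term is half the index on $Z\cup Q_n$, modulo $\Z$.
That index is
\[
\frac{c_1(\fs|_{Q_n})^2-\sigma(Q_n)-\sigma(Z)}8=-\frac{\sigma(Z)}8,
\]
which is odd.
\end{proof}

\subsection{Topological triviality}
\begin{lem}\label{lem:top}
On $X_n$ with $n\ge1$, the twist $f$ is topologically isotopic to the identity.
On $X_0$, so is $f^2$.
\end{lem}
\begin{proof}
For $n\ge1$, the union of $Q_n$ and the collar is simply connected with boundary $Y$.
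It contains the support of $f$, and $f$ acts trivially on its homology.
Apply Theorem~\ref{thm:OP}.

For $n=0$, let $\Delta$ be a contractible topological 4-manifold bounded by $Y$~\cite{Fre82}.
Put $C=\Delta\#-\Delta$.
This is a simply connected homology cobordism from $Y$ to itself.
The claim is that $N$ is homeomorphic to $N\cup_YC$ relative to the boundary.

By Freedman's theorem, $\Delta\cup_Y-\Delta$ is homeomorphic to $S^4$.
The closed manifold $(Y\times[0,1])\cup_\partial C$ is obtained from it by surgery on a $0$-sphere.
It is therefore $S^1\times S^3$, and $Y$ represents a generator of its third homology.
Let $V=D^2\times S^3$ be the filling.
The inclusion $Y\times[0,1]\to V$ is then a homology equivalence.

Glue $V$ to $N\times[0,1]$ along the collar in $N\times\{1\}$.
The result $W$ is a cobordism, relative to the boundary, from $N$ to $N\cup_YC$.
The perfect group $\pi_1(Y)$ maps trivially to $\pi_1(N)=\Z/2$.
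So both ends of $W$ include by isomorphisms on fundamental groups, and
\[
H_*(W,N;\Z[\Z/2])=H_*(V,Y\times[0,1];\Z)\otimes\Z[\Z/2]=0 .
\]
By duality $W$ is an $h$-cobordism.
The group $\Z/2$ is good and has trivial Whitehead group, so $W$ is a product by~\cite[Thm.~7.1A]{FQ90}.
This proves the claim.

By uniqueness of collars, the homeomorphism may be taken to carry the collar of $N$ to a collar inside $C$.
So $f$ is supported in a copy of $C$ in $X_0$.
Since $H_2(C)=0$, Theorem~\ref{thm:OP} applies to $f^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Put $f_0=f^2$, and $f_n=f$ for $n\ge1$.
Lemma~\ref{lem:top} gives (1).
By Proposition~\ref{prop:half} and Theorem~\ref{thm:criterion}, $f$ has infinite order in $\pi_0\Diff(X_n)$ for every $n$.

The involution $\rho$ of $Y$ extends over $N$ and over $Q$.
After an isotopy in the interior of $Q$, it extends over the blow-ups as well.
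Let $\varphi$ be the resulting diffeomorphism of $X_n$.
By Lemma~\ref{lem:circle}(2), $\varphi f\varphi^{-1}=f^{-1}$.

Suppose that $f^k$ is isotopic to a diffeomorphism supported in a ball.
The map $\varphi$ is isotopic to one that is the identity on this ball.
So $\varphi$ and $f^k$ commute in $\pi_0\Diff(X_n)$.
Then $f^{2k}$ is isotopic to the identity, and $k=0$.
This proves (2).
\end{proof}

\section{A stably exotic diffeomorphism}\label{sec:stable}
Recall that $M$ is the quotient of $S^2\times S^2$ by the antipodal map on both factors.
The diagonal descends to an $\mathbf{RP}^2\subset M$ whose normal bundle is isomorphic to its tangent bundle.
So $w_2(M)$ is nonzero on this $\mathbf{RP}^2$.

Fix a \spinc\ structure $\fs_M$.
Its first Chern class is the nonzero element of $H^2(M;\Z)=\Z/2$.
Its determinant line bundle is therefore flat, with holonomy $-1$ around the generator $\gamma$ of $\pi_1(M)$.

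Let $S=\#22(S^2\times S^2)$ and $X=M\#S$.
Give $X$ the sum of $\fs_M$ and the spin structure of $S$.
This is a torsion \spinc\ structure satisfying~\eqref{eq:index}.

\subsection{Pushing summands}
Write $Z^\circ$ for the complement of an open ball in a closed 4-manifold $Z$.
Then $X$ is obtained from $M$ by replacing a ball $D$ with $S^\circ$.

\begin{defn}
A \emph{decomposition} of $S$ into closed simply connected topological manifolds $Z_1,\dots,Z_k$ is a homeomorphism, relative to the boundary, between $S^\circ$ and the manifold obtained from $D$ by replacing disjoint balls $D_1,\dots,D_k$ with $Z_1^\circ,\dots,Z_k^\circ$.
The decomposition is \emph{smooth} if the $Z_i$ are smooth and the homeomorphism is a diffeomorphism.
\end{defn}

Fix a decomposition.
By isotopy extension, a loop of embeddings of $D_1\sqcup\dots\sqcup D_k$ in $M$ gives a diffeomorphism of $M$ that is the identity on these balls.
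This extends by the identity over the $Z_i^\circ$.
One obtains a homomorphism
\[
\pi_1(\mathrm{Fr}\,M)^k\to\pi_0\Homeo(X),
\]
where $\mathrm{Fr}\,M$ is the oriented frame bundle.

The kernel of $\pi_1(\mathrm{Fr}\,M)\to\pi_1(M)$ is generated by the rotation of a frame.
In the $i$-th factor, this rotation gives the Dehn twist along $\partial Z_i^\circ$.
That twist is topologically isotopic to the identity by Theorem~\ref{thm:OP}.
So the homomorphism factors through $\pi_1(M)^k=(\Z/2)^k$.

Let $p_i\in\pi_0\Homeo(X)$ be the class that pushes $Z_i$ around $\gamma$.
The $p_i$ commute, and
\begin{equation}\label{eq:order2}
p_i^2=1 .
\end{equation}

For a smooth decomposition $S=Z\#Z'$, pushing $Z$ around $\gamma$ with some choice of framing gives a \emph{diffeomorphism} $P_Z$ of $X$.

\begin{lem}\label{lem:compare}
Fix a decomposition into $Z_1,\dots,Z_k$ and a smooth decomposition $S=Z\#Z'$.
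Suppose that $H_2(Z)=\bigoplus_{i\in I}H_2(Z_i)$ inside $H_2(S)$.
Then $P_Z=\prod_{i\in I}p_i$ in $\pi_0\Homeo(X)$.
\end{lem}
\begin{proof}
Enclose the balls $D_i$ with $i\in I$ in one ball of $D$, and the remaining $D_i$ in a second, disjoint ball.
This gives a decomposition with two summands.
The push of the first summand is $\prod_{i\in I}p_i$.

The two summands have the same second homology in $H_2(S)$ as $Z$ and $Z'$, and their forms are even.
By Freedman's classification~\cite{Fre82,FQ90}, these identifications of lattices are induced by homeomorphisms of the punctured summands, relative to their boundaries.
Combine them with a diffeomorphism of $D$, fixed on $\partial D$, that matches the two pairs of balls.

The result is a homeomorphism $h$ of $S^\circ$ that fixes the boundary, acts trivially on $H_2$, and carries one decomposition to the other.
Extend it by the identity to $X$.
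Then $h$ conjugates $P_Z$ to $\prod_{i\in I}p_i$.
By Theorem~\ref{thm:OP}, $h$ is isotopic to the identity.
\end{proof}

\begin{lem}\label{lem:push}
The diffeomorphism $P_Z$ has type 1, and $e_1(P_Z)=\sigma(Z)/32$ in $\R/\Z$.
\end{lem}
\begin{proof}
Write $X=X'\#Z$ with $X'=M\#Z'$.
Then $P_Z=g\#\id$, where $g$ is the end of an ambient isotopy of $X'$ that moves a ball around $\gamma$.
This isotopy identifies $T_g$ with $X'\times S^1$.
The circle traced by the centre of the ball becomes the graph of $\gamma$ or of its inverse.

Use the flat connection pulled back from $X'$ and the bounding spin structure on $S^1$.
These data extend over $X'\times D^2$, so $\xi(T_g)=0$.
The holonomy of the determinant line bundle around the graph is $-1$.
Now apply Lemma~\ref{lem:sum} with $a=\frac12$.
The sign there is immaterial, because $\sigma(Z)/32\in\frac12\Z$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stable}}
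There is a diffeomorphism $S\cong K3\,\#-K3$~\cite{Gom88}.
Let $H$ denote the hyperbolic plane and $E_8$ the positive definite even unimodular lattice of rank eight.
Split $H_2(S)$ orthogonally as $\Lambda_1\oplus\Lambda_2\oplus\Lambda_3\oplus\Lambda_4$, where
\[
\Lambda_1\cong-E_8,\qquad\Lambda_2\cong-E_8\oplus3H,\qquad\Lambda_3\cong E_8,\qquad\Lambda_4\cong E_8\oplus3H,
\]
and $\Lambda_1\oplus\Lambda_2=H_2(K3)$.
By Freedman's classification, there is a topological decomposition of $S$ with $H_2(Z_i)=\Lambda_i$.

For $ij\in\{12,13,23\}$ there is a \emph{smooth} decomposition $S=Z_{ij}\#Z_{ij}'$ with $H_2(Z_{ij})=\Lambda_i\oplus\Lambda_j$.
For $ij=12$, take $Z_{12}=K3$.
For the other two pairs, the classification of indefinite even forms gives
\[
\Lambda_1\oplus\Lambda_3\cong8H,\quad\Lambda_2\oplus\Lambda_4\cong14H,\quad\Lambda_2\oplus\Lambda_3\cong\Lambda_1\oplus\Lambda_4\cong11H .
\]
By Wall~\cite{Wal64}, every isometry of $H_2(S)$ is induced by a diffeomorphism, which may be taken to be the identity on a ball.
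So the standard splittings of $S$ can be moved onto these sublattices.
This gives $Z_{13}=\#8(S^2\times S^2)$ and $Z_{23}=\#11(S^2\times S^2)$.

Define the diffeomorphism
\[
\Phi=P_{Z_{12}}\circ P_{Z_{13}}\circ P_{Z_{23}} .
\]
By Lemma~\ref{lem:compare} and~\eqref{eq:order2}, its class in $\pi_0\Homeo(X)$ is
\[
(p_1p_2)(p_1p_3)(p_2p_3)=1 .
\]
So $\Phi$ is topologically isotopic to the identity.

By Lemmas~\ref{lem:hom} and~\ref{lem:push},
\[
e_1(\Phi)=-\tfrac{16}{32}+0+0=\tfrac12\quad\text{in }\R/\Z .
\]
Now apply Lemma~\ref{lem:sum} with $X'=X$ and $Z=\#k(S^2\times S^2)$.
Since $\sigma(Z)=0$, every stabilization of $\Phi$ has type 1 and has $e_1=\frac12$.
By Lemma~\ref{lem:hom}, no stabilization is smoothly pseudo-isotopic to the identity.
\qed

\begin{rem}
The flat connection twists spinors by $\pm i$ around $\gamma$, so a summand pushed around $\gamma$ contributes a quarter of its Dirac index.
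For $K3$ this is $\frac12$.
Topologically the signature of $K3$ divides between two $E_8$ summands, each of which can be paired with the same summand of opposite sign.
The two extra pushes cancel because $\gamma$ has order two.
\end{rem}

\end{document}
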